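# Critical Interfaces and an Upper Bound for the Dynamic Exponent in Critical Relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat-bath dynamics of the critical two-dimensional Ising model on the $L\times L$ torus has relaxation and mixing times at most $L^{61/24+o(1)}$. The magnetization of the completely ordered initial state decays at least as fast as $t^{-3/61+o(1)}$, uniformly in $L$. Hence $z\le 61/24\approx2.54$. The bound follows from an isoperimetric inequality for increasing events, which is obtained from a holomorphic observable of the spin interface.

## 1 Introduction

At a continuous phase transition a system with a local dynamics relaxes slowly. Its relaxation time grows with the lattice size as $L^z$. For the two-dimensional Ising model the static exponents $\beta=1/8$ and $\nu=1$ are known exactly, but the dynamic exponent $z$ is not.

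Most of our knowledge of $z$ is numerical. Building on the short-time scaling theory of Janssen, Schaub and Schmittmann [1], Li, Schülke and Zheng [2] compared the early relaxation on lattices of different sizes and estimated $z=2.143(5)$. They also examined the decay $M(t)\sim t^{-\beta/(\nu z)}$ from the ordered state. Nightingale and Blöte [3] later obtained $z=2.1667(5)$.

Much less has been proved. The classical inequality $z\ge7/4$ [4,5] was raised to $z\ge2$ by Masaoka, Soejima and Watanabe [6]. In the other direction, Lubetzky and Sly [5] showed that the relaxation time is at most $L^C$ for some absolute constant $C$. To our knowledge no upper bound near the measured value has been published.

The purpose of this paper is to prove that, for every $z'>61/24$, the magnetization of the ordered initial state satisfies
$$M(t,L)\le C\,t^{-1/(8z')}\exp(-c\,t/L^{z'})\tag{1}$$
for all $t>0$ and all $L$. This has the finite size scaling form studied in [2], and it covers both early and late times.

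The exponent is the sum $15/8+2/3$. The first term is $2-\beta/\nu$. The second comes from a static inequality: an increasing event that depends appreciably on a box of size $n$ has on average at least $n^{-2/3-o(1)}$ pivotal spins. To prove it we use the parafermionic martingale of SLE, due to Smirnov [7], whose spin for the Ising interface is $5/3$. The new point is that its expectation remains holomorphic when the measure is conditioned on an event with too few pivotal spins. This forces such an event to be trivial.

Section 2 treats the interfaces and Sect. 3 the relaxation. The result is discussed in Sect. 4.

## 2 The Critical Interfaces with a Weight of Small Influence

We consider the Ising model on the square lattice with weight
$$\exp\Big(J_c\sum_{\langle ij\rangle}\sigma_i\sigma_j\Big),\qquad J_c=\tfrac12\log(1+\sqrt2).$$
In this section the lattice spacing is $\delta\to0$. All other lengths are fixed in this limit. We write $o(1)$ for a term that tends to zero with $\delta$, in $L^1$ if it is random.

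A *polygon* is a simply connected lattice domain whose boundary spins change sign at $2N\ge2$ marked points. Plus spins count as connected across diagonals, so the interfaces are disjoint simple curves. Exactly $N$ of them join the marked points. An exploration of interfaces reveals the adjacent spins and all components that it cuts off.

Let $E_B$ be the conditional expectation given all spins outside $B$. For the indicator $h$ of an event, the *influence* of $B$ is
$$\iota(B)=E|h-E_Bh|=2E\,\mathrm{Var}(h\mid\sigma_{B^c}).$$
It increases with $B$, and its mean does not increase when we condition on an exploration. Moreover
$$|E[hG]|\le\|G\|_\infty\,\iota(B)\qquad\text{if }E_BG=0.\tag{2}$$
We fix $\alpha\in(2/3,3/4)$ and define
$$\|h\|=\sum_{s}s^{-\alpha}\sum_{y\in s\mathbb Z^2}\iota(B(y,4s)),\tag{3}$$
where $s$ runs over the powers of two in $[\delta,1/32]$. The discs in (3) are called grid discs. The aim of this section is the following statement.

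**Proposition 1.** *Let uniformly bounded polygons converge in the Carathéodory sense to a polygon with distinct marked points, and let $h=h_\delta$ be indicators with bounded $\|h\|$. Then $h$ is asymptotically independent of the $N$ interfaces. That is, its covariance with any bounded continuous function of their images in the unit disc tends to zero.*

We use the following known results.

**(A)** In the critical FK model, for all boundary conditions, a topological rectangle is crossed with a probability bounded away from 0 and 1 in terms of its extremal length. This probability tends to 0 as the extremal length diverges. An annulus with radii $r$ and $R\ge2r$ is crossed with probability at most $\min\{1-c,C(r/R)^{1/8}\}$ [8]. In particular, spin circuits and crossings of either sign have probability at least $c$ in interior regions of fixed shape.

**(B)** The probability $\pi_{2j}(r,R)$ of $2j$ interface crossings of an annulus is at most $C(r/R)^{(16j^2-1)/24-\eta}$ for every $\eta>0$ [9]. The exponents for four and six crossings are $21/8$ and $143/24$. The number of crossings of an annulus of fixed shape therefore has bounded moments, since $k$ crossings force $2j$ crossings around one of $O(k)$ discs of relative radius $O(j/k)$.

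**(C)** The $N$ interfaces, mapped to the disc, converge to SLE$_3$ for $N=1$ [10,11] and to multiple SLE$_3$ in general [12–15]. Every link pattern has a positive limiting probability. Given the pattern, the limit is the unique law under which each curve is an SLE$_3$ given the others [13].

For $N=2$, let the marked points be $b_1<\dots<b_4$ in half-plane coordinates, and put
$$b_{ij}=b_j-b_i,\qquad q=\frac{b_{12}b_{34}}{b_{13}b_{24}}.$$
For $q\le1/2$ the pattern $(14)(23)$ has probability comparable to $q^{5/3}$. On the pattern $(12)(34)$, the curve $\gamma$ from $b_1$ has density
$$\frac{b_{12}^{-1}\,K_\gamma}{(b_{12}b_{34})^{-1}-(b_{13}b_{24})^{-1}+(b_{14}b_{23})^{-1}}\tag{4}$$
with respect to SLE$_3$. Here $K_\gamma^2$ is the boundary Poisson kernel between $b_3$ and $b_4$ outside $\gamma$, normalized to be $b_{34}^{-2}$ in the half-plane [14].

**(D)** SLE$_3$ between the ends of a strip comes within distance $\tau$ of a given boundary point with probability at most $C\tau^{5/3}$ [16]. It makes an unforced crossing of an annulus with probability at most $C(r/R)^c$ [11]. For $N=2$, both curves hit $B(x,s)$ with probability comparable to $s^{21/8}$, locally uniformly in $x$ [17].

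Statements about converging polygons will also be applied, by passing to subsequences, to the tight families of polygons produced by explorations.

We first need a decoupling estimate. Take an Ising model in which some spins are pinned, and two disjoint sets $F,F'$ of free sites. Let $Z(\xi,\xi')$ be the partition function with configurations $\xi,\xi'$ on these sets, and put
$$\chi=\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)}.$$

**Lemma 1.**

*(a) The joint law of $\sigma_F,\sigma_{F'}$ has a density between $\chi^{-2}$ and $\chi^2$ with respect to the product of its marginals.*

*(b) If an annulus with radii $r$ and $R\ge2r$ separates $F$ from $F'$, then $\chi-1\le C(r/R)^{1/8}$, whatever spins are pinned.*

*(c) Let $F,F'$ be the ends $(b_1b_2)$, $(b_3b_4)$ of a topological rectangle with $q\le1/2$, at a distance bounded below from each other. If its sides and all pinned spins are plus, then $\chi-1\le2q^2+o(1)$.*

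*Proof.* (a) By the FKG lattice condition, $\log Z$ is supermodular. Hence
$$0\le\log\frac{Z(\xi,\xi')Z(-,-)}{Z(\xi,-)Z(-,\xi')}\le\log\chi,$$
which gives the claim. Supermodularity also shows that pinning part of $F$ or $F'$ does not increase $\chi$.

(b) Contract $F$ to one spin. With a suitable field on this spin, switching $F'$ from minus to plus changes its mean by $2\tanh(\frac14\log\chi)$. By the inequality of Ding, Song and Sun [18], such a response is largest when all other fields are zero, including those produced by pinned spins. It then equals twice the FK probability that $F$ and $F'$ are connected. Now use (A).

(c) We first remove the interior pinned spins. The derivative of $\log\chi$ with respect to a field at a site is
$$m^{++}-m^{-+}-m^{+-}+m^{--},$$
where the $m$'s are the means of that spin for the four choices of signs on $F,F'$. Take independent copies $\sigma^1,\dots,\sigma^4$ for these choices, in this order. The combinations
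$$\sigma^1+\sigma^2+\sigma^3+\sigma^4,\quad\sigma^1+\sigma^2-\sigma^3-\sigma^4,\quad\sigma^1-\sigma^2+\sigma^3-\sigma^4,\quad-\sigma^1+\sigma^2+\sigma^3-\sigma^4$$
all feel non-negative fields. By the Ellis–Monroe inequality [19] they have non-negative means. The derivative is therefore non-positive, and removing plus pinnings can only increase $\chi$.

Write $\chi=\lambda(-)/\lambda(+)$ with $\lambda(\xi)=Z(\xi,-)/Z(\xi,+)$. Let $F$ be minus, and let $\gamma$ be a possible interface from $b_1$ to $b_2$ that does not touch $F'$. Let $\lambda(\gamma)$ be the same ratio in the domain beyond $\gamma$. By FKG, $\lambda(\gamma)\le\lambda(+)$. Thus
$$\frac{P^{--}(\gamma)}{P^{-+}(\gamma)}=\frac{\lambda(\gamma)}{\lambda(-)}\le\frac1\chi.$$
For converging rectangles we sum over curves close to $F$ and use (4) with $K_\gamma\to b_{34}^{-1}$. This gives $\limsup\chi\le1+q^2/(1-q)$. If the rectangles degenerate, then $q\to0$, and $\chi\to1$ by (A) and the proof of (b). ∎

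Now let $N=1$, and let $\gamma$ be the interface in the polygon $D$. Let $\Phi$ map $D$ onto the strip $\mathbb R+i(0,\pi)$, with the marked points sent to $\mp\infty$. The observable is
$$\psi_D(x)=\Phi'(x)^{5/3}.$$
Let $\rho(x)$ be the distance from $x$ to $\partial D$, and $\tau(x)$ the distance from $\Phi(x)$ to the boundary of the strip. Koebe's theorem gives $|\psi_D|\asymp(\tau/\rho)^{5/3}$.

For a region $H$, reveal $\gamma$ from each end until it first reaches $H$, and denote this information by $\mathcal G_H$. For $x\in H$, let $\psi_H(x)$ be the observable of the slit domain, with the branch continued along the exploration. Put $\psi_H=0$ if $\gamma$ misses $H$.

In Loewner coordinates, the $k$-th power of $g_t'/(g_t-W_t)$ has an Itô drift proportional to $k(3(k+1)/2-4)$, which vanishes at $k=5/3$. The observable is bounded away from the slits and tends to zero when the curve is completed. We may therefore apply optional stopping, first from one end and then from the other. With (C), this gives for $x\in H'\subset H$
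$$E[\psi_{H'}(x)\mid\mathcal G_H]=\psi_H(x)+o(1),\qquad E\psi_H(x)=\psi_D(x)+o(1).\tag{5}$$

The increments of this martingale depend on distant parts of the curve. Nevertheless, resampling the nearby spins almost averages them to zero.

**Lemma 2.** *Let $B(x,\varepsilon)\subset B'\Subset B\subset B(x,12\varepsilon)$ be discs, and put*
$$G=\varepsilon^{5/3}\big(\psi_{B'}(x)-E[\psi_{B'}(x)\mid\mathcal G_B]\big).$$
*For $12\varepsilon\le R\le\rho(x)/2$,*
$$|E_{B(x,R)}G|\le C(\varepsilon/R)^{2+\alpha}\,\mathbf 1\{\gamma\text{ hits }B(x,R)\}+o(1).$$

*Proof.* The variable $G$ is bounded and vanishes unless $\gamma$ hits $B$. We work on this event and may assume that $R/\varepsilon$ is large. Write $B_r=B(x,r)$ for $r=2^k\varepsilon$, and $(r,r')$ for annuli centred at $x$. Let $\mathcal H_r$ be generated by $\mathcal G_B$ and the spins in $B_r$.

*Step 1: the oscillation of $G$ given $\mathcal H_r$.* Continue $\gamma$ from both tips until the two pieces meet or leave $B_r$. If they meet, $G$ is determined. Otherwise $(16\varepsilon,r)$ has at least four crossings, and only a middle arc of $\gamma$ is unknown.

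Let $r'\le r/2$ be the largest dyadic radius for which $(r',r)$ has fewer than six crossings, with $r'=16\varepsilon$ if there is none above this value. For $r'>16\varepsilon$, every possible middle arc avoids $B_{r'}$.

The imaginary part of the strip map is $\pi$ times a harmonic measure. By Beurling's estimate, changing the middle arc changes the derivative of this map at $x$ by at most $C\varepsilon^{-1}(\varepsilon/r')^{1/2}$. Any two middle arcs are isotopic in the complement of $B_{r'}$ and of the known pieces, because its components are simply connected. The same estimate holds along the isotopy. So either the branch of the power is unchanged, or both derivatives are themselves of this small order.

The oscillation of $G$ is thus at most
$$X_r=C(\varepsilon/r')^{1/2}\,\mathbf 1\{(16\varepsilon,r)\text{ has at least four crossings}\},$$
a function of the spins in $B_r$. By (B) and Lemma 1(b),
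$$EX_r\le C\sum_{r'}(\varepsilon/r')^{1/2}\pi_4(16\varepsilon,r')\pi_6(2r',r)\le C(\varepsilon/r)^3.\tag{6}$$

*Step 2: decoupling across $(r,R/2)$.* Let $\chi_r$ be the ratio of Lemma 1, given $\mathcal G_B$, between the inside and the outside of this annulus. We always have $\chi_r-1\le C(r/R)^{1/8}$.

Suppose that $R/r$ is large and that the annulus has exactly two crossings. They belong to the slits and cut the annulus into two sectors, one with plus sides and one with minus sides. A chord of $B$ joining the tips divides the slit domain into two halves, each with boundary spins of a single sign. Hence the unexplored part that crosses a sector touches only pinned spins with the sign of its sides.

Since $\chi_r$ factorizes over components, Lemma 1(c) gives $\chi_r-1\le C(q_+^2+q_-^2)+o(1)$, where $q_\pm$ are the cross-ratios of the sectors. Their extremal lengths are at least $\frac1{2\pi}\log(R/2r)$, so $q_\pm\le C(r/R)^{1/2}$. Consequently $\chi_r-1\le Y_r+o(1)$, where
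$$Y_r=\begin{cases}C(r/R)^{1/8}&\text{for four or more crossings,}\\ C(r/R)^{1/6}\,(q_+^{5/3}+q_-^{5/3})&\text{for exactly two crossings,}\end{cases}$$
and $Y_r=0$ otherwise. This is a function of the spins in the annulus.

To estimate its mean, condition on two given lattice paths being crossings, with their plus sides facing a sector of cross-ratio $q$. With minus ends, the sector would contain a minus crossing with probability at least $cq^{5/3}-o(1)$, by (C). By Lemma 1(b), for any spins on the ends it contains a minus path across $(2r,R/8)$ with a comparable probability. Such a path forces four interface crossings.

Now sum over the pairs of paths. Their number in a configuration is at most the square of the number of crossings of $(R/4,R/2)$. By (B) and Lemma 1(b),
$$E[q_\pm^{5/3};\ \text{exactly two crossings}]\le C\pi_4(2r,R/8)+o(1).$$
Since $21/8+1/8>2+\alpha$, we obtain
$$EY_r\le C(r/R)^{2+\alpha}+o(1).\tag{7}$$
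For bounded $R/r$ we simply take $Y_r=C$.

*Step 3: summation.* Expand $G$ in martingale differences $d_r$ along the filtration $\mathcal H_r$, for $32\varepsilon\le r\le R/4$. Each has mean zero given $\mathcal G_B$, and $|d_r|\le X_{r/2}$, with $X_{16\varepsilon}=C$. Lemma 1(a), applied given $\mathcal G_B$, yields
$$|E_{B_R}d_r|\le C\,E_{B_R}[(\chi_r-1)|d_r|]\le C\,E_{B_R}[X_{r/2}Y_r]+o(1).$$
By Lemma 1(b), (6) and (7), this is at most $C(\varepsilon/r)^3(r/R)^{2+\alpha}+o(1)$. The remainder of the expansion contributes at most $C(\varepsilon/R)^3$ by (6). Summing over $r$ proves the lemma. ∎

We now insert the weight $h$. Along a subsequence the influences of the grid discs converge, as do $\|h\|$ and
$$Eh\to\bar h,\qquad E[h\,\psi_B(x)]\to U_B(x)$$
for all rational discs $B$. Each $U_B$ is holomorphic in $B$. In the next two lemmas, influences and probabilities denote their upper limits.

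Let $\theta_y$, $y\in\varepsilon\mathbb Z^2$, be a smooth partition of unity with supports in $B(y,\varepsilon)$ and gradients $O(1/\varepsilon)$. For dyadic $\varepsilon$ define
$$U_\varepsilon=\sum_y\theta_y\,U_{B(y,4\varepsilon)}.$$
For $A\ge1$, let $\Theta_A(x)$ be $\iota(B(x,A\rho))$ plus the sum of the influences of all grid discs inside $B(x,\rho/2)$. Counting how often each grid disc is used, we find from (3) that, for small $\rho_A$ and $\rho\le\rho_A$,
$$\Theta_A\le C_A\rho^\alpha,\qquad\int_{\rho\le\rho_A}\Theta_A\,\rho^{-2-\alpha}\,d^2x<\infty.\tag{8}$$

**Lemma 3.** *There is a holomorphic function $U$ on $D$ such that, for compact $K\subset D$,*
$$\int_K|U-U_\varepsilon|\le C_K(1+\|h\|)\,\varepsilon^{1/3+\alpha}.\tag{9}$$
*If $\rho(x)$ is small, $\kappa\le1/100$ and $B(x,2\kappa\rho)\subset B\subset B(x,3\kappa\rho)$, then*
$$|U(x)-U_B(x)|\le|\psi_D(x)|\,\big(C\kappa+C_\kappa\tau^{-5/3}\Theta_1(x)\big).\tag{10}$$

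*Proof.* Let $\Delta_\varepsilon(x)$ be the supremum of $|U_B(x)-U_{B'}(x)|$ over discs lying between $B(x,\varepsilon)$ and $B(x,10\varepsilon)$. Compare both discs with a slightly larger one. Telescope the resulting $G$ with the operators $E_{B(x,s)}$, where $s=R,R/2,\dots$. Then (2), (5) and Lemma 2 give
$$\Delta_\varepsilon(x)\le C\varepsilon^{1/3+\alpha}\Big[\sum_{\varepsilon\le s\le R}\frac{\iota(B(x,s))}{s^{2+\alpha}}+\frac{P(\gamma\text{ hits }B(x,R))}{R^{2+\alpha}}\Big].\tag{11}$$
With $R$ fixed, $\int_K\Delta_\varepsilon$ is bounded by the right side of (9). Since each $U_B$ is holomorphic and $\sum_y\bar\partial\theta_y=0$,
$$|U_\varepsilon-U_{2\varepsilon}|\le\Delta_\varepsilon,\qquad|\bar\partial U_\varepsilon|\le C\Delta_\varepsilon/\varepsilon.$$
The first inequality gives a limit $U$ satisfying (9). The second gives $\int_K|\bar\partial U_\varepsilon|=O(\varepsilon^{\alpha-2/3})\to0$, so $U$ is holomorphic by Weyl's lemma. This is the origin of the exponent $2/3$.

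For (10), apply the mean value property to $U-U_B$ on $B(x,\kappa\rho)$, and use (11) with $R=\rho/8$. On this disc the average of $\iota(B(\cdot,s))$ is at most $C_\kappa(s/\rho)^2\Theta_1(x)$. The hitting probability is at most $C\tau^{5/3}$ by (D). It remains to sum over $\varepsilon\le\kappa\rho$. ∎

**Lemma 4.** $U=\bar h\,\psi_D$.

*Proof.* Put $u=U/\psi_D$. For the disc in (10) we have $|U_B|\le C_\kappa|\psi_D|$ by (D). Thus, for small $\rho$,
$$|u|\le C(1+\tau^{-5/3}\Theta_1).\tag{12}$$

We need finer estimates in two positions of $w=\Phi(x)$. In each we choose a region $H$ in strip coordinates, depending on a large number $m$.

(i) If $\tau$ is small, $H$ is the half-disc of radius $m\tau$ about the boundary point nearest to $w$. The conformal map from the slit strip to the strip has a positive derivative on the diameter of $H$. By reflection and distortion, $\psi_H(x)/\psi_D(x)$ is zero or has argument $O(1/m)$.

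(ii) If $\tau=\pi/2$, $H$ is the rectangle $\{w':|\mathrm{Re}(w'-w)|\le m\}$. Then $\psi_H(x)/\psi_D(x)=1+O(e^{-m})$.

In both cases (5) gives
$$E[h\psi_B]=E\big[E[h\mid\mathcal G_H]\,\psi_H\big]+E\,\mathrm{Cov}(h,\psi_B\mid\mathcal G_H)+o(1).$$
Divide the first term by $\psi_D$. In case (i) the imaginary part is $O(1/m)$, because $E\psi_H=\psi_D+o(1)$. In case (ii) the result is $\bar h+O(e^{-m})$.

Let $\mathcal L$ be the event that the arc left unexplored by $\mathcal G_H$ is not contained in $B(x,\sqrt A\rho)$. Outside $\mathcal L$, $\psi_B$ is determined by $\mathcal G_H$ and the spins in this disc. Replacing $h$ by $E_{B(x,A\rho)}h$ and using Lemma 1(b), we bound the covariance term by
$$C_\kappa\rho^{-5/3}\big[\iota(B(x,A\rho))+A^{-1/16}(m\tau)^{5/3}+P(\mathcal L)\big].$$

For fixed $m$, the ratio $P(\mathcal L)/\tau^{5/3}$ can be made arbitrarily small. By Koebe's theorem it suffices to confine the arc to a bounded hyperbolic distance from $x$ and then take $A$ large. In case (ii) this follows from translation invariance, since the arc is a compact subset of the open strip.

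In case (i) both tips lie on $\partial H$, so leaving the half-disc of radius $m'\tau$ is an unforced crossing. By (D) this has probability at most $C(m/m')^c(m\tau)^{5/3}$. The probability of coming within $\tau/m''$ of the diameter of that half-disc is at most $Cm'm''(\tau/m'')^{5/3}$. We take first $m'$ and then $m''$ large.

Choose $\kappa,m,A$ in this order and use (10). For every $\eta>0$ we obtain $A,C_\eta,\tau_0$ such that, for small $\rho$,
$$|\mathrm{Im}\,u|\le\eta+C_\eta\tau^{-5/3}\Theta_A\quad(\tau\le\tau_0),\qquad|u-\bar h|\le\eta+C_\eta\Theta_A\quad(\tau=\pi/2).\tag{13}$$

It remains to control these errors near a rough boundary. Let $\varphi$ map the unit disc conformally onto $D$, and write $x=\varphi((1-v)e^{i\vartheta})$. Then $\tau\ge cv$ and $\rho\asymp v|\varphi'|$, so
$$\tau^{-5/3}\Theta_A\le CXY,\qquad X=v^{\alpha-2/3}|\varphi'|^\alpha,\qquad Y=v^{-1}\rho^{-\alpha}\Theta_A.$$
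By (8), $\iint Y\,d\vartheta\,dv/v$ converges near $v=0$. Hence $\int Y\,d\vartheta\to0$ along some sequence $v\to0$. For small $k>0$, every conformal map satisfies $\int|\varphi'|^k d\vartheta=O(v^{-4k^2})$ [20]. Hence $\int X^kd\vartheta\to0$ for small $k$.

Along this sequence, $\log(1+XY)\le X^k/k+Y$ tends to zero in $L^1(d\vartheta)$. By (12) and the subharmonicity of $\log|u|$, the function $u$ is bounded. The first inequality in (13) then gives $|\mathrm{Im}\,u|\le\eta$ throughout $D$. Thus $u$ is a real constant. The second inequality, together with (8) as $\rho\to0$, identifies it as $\bar h$. ∎

*Proof of Proposition 1.* We may assume $\bar h>0$. Let $P^h$ be a subsequential limit of the law of the interfaces given $h=1$. It is absolutely continuous with respect to the unconditioned limit, and we must show that the two laws agree.

*The case $N=1$.* In half-plane coordinates, stop $\gamma$ when it leaves a large half-disc. Let $f$ be a test function supported farther out, and put
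$$\Psi_\varepsilon=\int f\sum_y\theta_y\psi_{B(y,4\varepsilon)}.$$
This random variable is the same whether computed in $D$ or in the slit domain $D_t$ at an earlier time $t$. Apply (9) and Lemma 4 in $D_t$, given the explored information $\mathcal F_t$. The conditional norm of $h$ has bounded mean and enters (9) linearly. Truncating it at a large value, we obtain
$$E\Big|E[h\Psi_\varepsilon\mid\mathcal F_t]-E[h\mid\mathcal F_t]\int f\psi_{D_t}\Big|\le C\varepsilon^{1/3+\alpha}+o(1).$$
The first term is a martingale. Letting $\delta\to0$ and then $\varepsilon\to0$, we see that the stopped process $\psi_{D_t}(x)$ is a $P^h$-martingale. As $x\to\infty$,
$$\psi_{D_t}(x)/\psi_D(x)=1+\tfrac53W_t/x+O(x^{-2}).$$
So the driving function $W_t$ is a continuous local martingale. By absolute continuity its quadratic variation is $3t$. By Lévy's theorem, $P^h$ is the law of SLE$_3$.

For general $N$ we apply this to each curve given the others. By the uniqueness in (C), the limiting conditional mean of $h$ given the curves is a number $V$ that depends only on the link pattern. We must show that $V$ is constant.

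*The case $N=2$.* Let $\Xi$ indicate that the plus arcs are connected, and let $\mathcal A_s$ be the event that both curves hit $B(x,s)$. Explore from all four ends up to $B(x,s)$. Call this information $\mathcal G$, and put $p=E[\Xi\mid\mathcal G]$. By (C), $p$ converges to a function of the limiting curves. Therefore
$$E[h(\Xi-p)]\to(V_1-V_0)\,E[p(1-p)].\tag{14}$$

On $\mathcal A_{s/2}$, every boundary arc is joined to $B(x,s/2)$ by a path of its own sign. A plus circuit in $(s/2,s)$ then connects the plus arcs, and likewise for minus. By FKG and (A), both $p$ and $1-p$ are at least $cP(\mathcal A_{s/2}\mid\mathcal G)$. By (D), $E[p(1-p)]\ge cs^{21/8}$.

On the other hand, $\Xi=p$ outside $\mathcal A_s$. On $\mathcal A_s$, the value of $\Xi$ is determined by $\mathcal G$ and the spins in $B(x,\sqrt As)$, unless $(s,\sqrt As)$ has six crossings. This exception has probability at most
$$C\pi_6(s,\sqrt As)P(\mathcal A_{2\sqrt As})\le CA^{-1}s^{21/8}.$$
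By Lemma 1(b), the left side of (14) is thus bounded in modulus by $\iota(B(x,As))+CA^{-1/16}s^{21/8}$. Summing over $x\in s\mathbb Z^2$ in a fixed interior disc gives
$$|V_1-V_0|\,s^{5/8}\le C_As^\alpha+CA^{-1/16}s^{5/8}.$$
Since $\alpha>5/8$, letting $s\to0$ and then $A\to\infty$ yields $V_1=V_0$.

*The case $N>2$.* Condition on $N-2$ curves that leave the other four marked points on one face. The previous case shows that $V$ is unchanged when two links on a common face are switched. Such switches connect all link patterns. ∎

## 3 The Critical Relaxation from the Ordered State

So far we have shown that an event of small influence is independent of the interfaces. For an increasing event we can conclude that it does not depend on the interior spins at all. This leads to the following inequality, in which $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$.

**Theorem 1.** *For every $a>2/3$ there is a constant $C$ such that, for every $n\ge1$, every boundary configuration around $\Lambda_{8n}$ and every increasing function $g$,*
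$$E|g-E_{\Lambda_n}g|\le Cn^a\sum_{x\in\Lambda_{8n}}E|g-E_{\{x\}}g|.\tag{15}$$

The proof uses a sweep of block updates, of the kind familiar from sampling under spatial mixing [21]. Cut a square $Q$ into cells $C_1,C_2,\dots$ of side $s$. Let $3C_i$ be the concentric square of side $3s$, and resample successively the blocks
$$B_i=(3C_i\cap Q)\setminus(C_1\cup\dots\cup C_{i-1}).$$
The resulting Markov operator $S=E_{B_1}E_{B_2}\cdots$ is monotone and preserves the Gibbs measure. Since each factor contracts $L^1$,
$$E|h-Sh|\le\sum_i\iota(3C_i)\le Cs^\alpha\|h\|.\tag{16}$$

The cell $C_i$ receives its final spins at step $i$. By Lemma 1(b), their law is comparable to the Gibbs law given the earlier cells. Thus, if $Q$ is the whole domain, with Gibbs measure $\mu$, then
$$C_s^{-1}\mu\le S(\sigma,\cdot)\le C_s\,\mu\qquad\text{for all }\sigma,\tag{17}$$
where $C_s$ depends only on the number of cells. The same holds on a torus.

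*Proof of Theorem 1.* By integration over level sets it suffices to treat indicators $h$ of increasing events. Let $J(n)$ be the largest ratio $\iota(\Lambda_n)/\sum_x\iota(\{x\})$ over non-trivial increasing events and boundary configurations.

Suppose that $J(n)/n^a$ is unbounded. Then there is a sequence $n\to\infty$ with $J(m)\le(m/n)^aJ(n)$ for all $m\le n$. Take an extremal $h$ for each such $n$. Rescale by $\delta=1/n$, so that $\Lambda_n$ becomes $Q=[-1,1]^2$, and fix $\alpha\in(2/3,\min\{a,3/4\})$.

*Step 1: normalization.* Apply the definition of $J$ to squares around the grid discs of scale $s$ that meet $Q'=[-3,3]^2$. Their eightfold enlargements have bounded overlap, so the sum of their influences is at most $Cs^a\iota(Q)$. We can therefore fix the spins outside $Q'$ so that, in the domain $Q'$,
$$\|h\|\le C\iota(Q),\qquad\iota(Q)>0.$$

Let $p=\min\{Eh,1-Eh\}$, so that $\iota(Q)\le2p$. For the sweep of $Q'$, (16) and (17) give
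$$\max\{2p(1-C_sp),\ p/C_s\}\le E|h-Sh|\le Cs^\alpha\iota(Q).$$
Fix $s$ so small that the right side is at most $p$. The first entry on the left gives $p\ge1/(2C_s)$, and the second then bounds $\iota(Q)$ below. We have arrived at
$$\|h\|\le C,\qquad\iota(Q)\ge c.\tag{18}$$

*Step 2: reduction to a polygon.* Reveal the spins outside $B(0,5/2)$. Follow every interface inwards from this circle until it ends or reaches $B(0,r)$, where $5/2-r\in[w,2w]$. The component $D$ containing $B(0,r)$ is a polygon whose marked points are the tips, provided there are any.

The annulus contains of order $1/w$ separated boxes. In each, crossings of both signs have conditional probability at least $c$, by (A). So for small fixed $w$ there are tips with probability close to one. Their number is tight by (B).

The tips are also separated with high probability. If two are within distance $\eta$, then either they are joined by an arc of diameter at most $\eta'$, or some annulus with radii of order $\eta$ and $\eta'$ has four crossings. In the first case the distance of an interface from the origin is within $\eta'$ of $r$. This has small probability on average over $r$ when $\eta'$ is small. The second case has probability at most $C\eta^{-2}(\eta/\eta')^{5/2}$, which vanishes as $\eta\to0$.

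The exploration preserves the mean of $\iota(Q)$ and does not increase the mean of $\|h\|$. We can thus select outcomes for which (18) holds with new constants and the polygons converge as required in Proposition 1. From now on $E$ refers to $D$.

*Step 3: the contradiction.* Let $\Omega=B(0,3/2)$. Let $\mathcal E^\pm$ be the event that the $N$ interfaces avoid $\Omega$ and leave it in a face with boundary spins $\pm$. The event $\mathcal E^+$ is increasing, since it says that each minus arc is separated from $\Omega$ by a plus path with ends on plus arcs. Likewise $\mathcal E^-$ is decreasing. Both are continuity events of positive limiting probability. By Proposition 1,
$$E[h\mid\mathcal E^+]-E[h\mid\mathcal E^-]\to0.\tag{19}$$

Put $g=E[h\mid\sigma_\Omega]$, an increasing function, and let $\mu^\pm$ be the measures on $D$ with constant boundary spins. FKG given $\sigma_\Omega$, followed by monotonicity in the domain, gives
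$$E[h\mid\mathcal E^+]\ge E[g\mid\mathcal E^+]\ge\mu^+(g).$$
The reverse inequalities hold for minus.

Construct $\sigma^\pm\sim\mu^\pm$ from one wired FK configuration, colouring the boundary cluster $\pm$ and all other clusters identically. Let $\mathcal N$ be the event that, for every cell of $Q$, the ring $3C_i\setminus C_i$ contains an open circuit connected to $\partial D$. By (A), $P(\mathcal N)\ge c_s>0$. Since $\sigma^+\ge\sigma^-$,
$$\mu^+(g)-\mu^-(g)\ge c_s\,E[g(\sigma^+)-g(\sigma^-)\mid\mathcal N].\tag{20}$$

Given $\sigma^+$, the open edges form a Bernoulli percolation on the edges with equal spins. Hence the law of $\sigma^+$ given $\mathcal N$ has an increasing density with respect to $\mu^+$. This density vanishes unless every ring contains a plus circuit.

Sample this law first outside $Q$, where it dominates the law in the polygon, and then cell by cell. At step $i$, condition in addition on the outermost plus circuit in $3C_i\setminus C_i$ and on its exterior. Inside it we have a Gibbs measure with an increasing tilt. Thus the spins of $C_i$ dominate those obtained by resampling $B_i$ with plus on all boundary sites not yet sampled.

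It follows that $\sigma^+$ dominates the outcome of the sweep of $Q$ started with all of $Q$ plus. Since $S$ commutes with conditioning on $\sigma_\Omega$,
$$E[g(\sigma^+)\mid\mathcal N]\ge E[Sg(+_Q,\sigma_{Q^c})]=E[Sh(+_Q,\sigma_{Q^c})].$$
The symmetric bound holds for $\sigma^-$. The difference in (19) is therefore at least
$$c_sE[Sh(+_Q,\sigma_{Q^c})-Sh(-_Q,\sigma_{Q^c})]\ge c_sE|Sh-E_QSh|\ge c_s\big(\iota(Q)-Cs^\alpha\|h\|\big).$$
By (18) this is bounded below for a small fixed $s$, which contradicts (19). ∎

We turn to the dynamics on the $L\times L$ torus, with Gibbs measure $\mu$. Each spin receives heat-bath updates at rate one, so the generator is $\sum_x(E_{\{x\}}-1)$. Let $M(t,L)$ be the magnetization per site for the initial state with all spins plus.

**Theorem 2.** *For every $z'>61/24$ there are $C,c>0$ such that (1) holds for all $L$ and all $t>0$. The inverse spectral gap is at most $CL^{z'}$, and the total variation mixing time is at most $CL^{z'}\log L$.*

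*Proof.* Put $a=z'-15/8>2/3$. We may assume that $L$ is large. By reversibility, the law at time $t$ has density $g(\sigma)=P_t(\sigma,+)/\mu(+)$. As is well known [22], this density is increasing. Thus $g-E_{\{0\}}g$ has the sign of $\sigma_0$, and
$$-\dot M=E[(g-E_{\{0\}}g)\,\sigma_0]=E|g-E_{\{0\}}g|.$$
Theorem 1 and translation invariance give, for $n\le L/20$,
$$E|g-E_{\Lambda_n}g|\le Cn^{2+a}(-\dot M).\tag{21}$$

By (A), $|E_{\Lambda_m}\sigma_0|\le Cm^{-1/8}$. Telescope $\sigma_0$ with these conditional expectations over dyadic $m\le n$. Applying (2) and (21) to each difference, we obtain
$$M\le Cn^{z'}(-\dot M)+Cn^{-1/8}E|g-1|.\tag{22}$$

Cut the torus into a fixed large number of cells. By (17) the sweep strictly contracts the $L^1$ norm of functions with mean zero. With (21), this gives
$$E|g-1|\le CE|g-Sg|\le CL^{2+a}(-\dot M).$$
Taking $n$ of order $L$ in (22) now yields $-\dot M\ge cL^{-z'}M$.

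If $M\ge C'L^{-1/8}$ with $C'$ large, we can instead use $E|g-1|\le2$ and take $n$ to be a large multiple of $M^{-8}$. This yields $-\dot M\ge cM^{1+8z'}$. For smaller $M$ the same inequality follows from the preceding one. Hence at all times
$$-\dot M\ge cM\max\{M^{8z'},L^{-z'}\}.$$
Integrating the first bound on $[0,t/2]$ and the second on $[t/2,t]$ proves (1).

Finally, under the monotone coupling, the evolutions from the two ordered states differ at a given site with probability $M(t,L)$. They enclose the evolution from every other state. The total variation distance from equilibrium is thus at most $L^2M(t,L)$ for any initial state. The bounds on the gap and the mixing time follow. ∎

## 4 Discussion

We have bounded the critical relaxation of the two-dimensional Ising model by means of a static inequality for increasing events. If $z$ denotes the upper limit of $\log t_{\rm rel}/\log L$, where $t_{\rm rel}$ is the inverse spectral gap on the torus, our result is
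$$z\le\frac{61}{24}=2.5416\ldots$$

The same bound holds for the exponent read from the decay $M(t)\sim t^{-1/(8z)}$ on large lattices. It also holds for the mixing time from every initial state, including the disordered one studied in [2]. By comparison of Dirichlet forms, the bound on $t_{\rm rel}$ extends to the Metropolis dynamics.

Together with [6], the rigorous range is now $2\le z\le61/24$, in place of $2\le z<\infty$. This does not sharpen the numerical values $2.143(5)$ [2] and $2.1667(5)$ [3], both of which lie in the interval. The constants in (1) come from a compactness argument and are not explicit.

The crossing event in the proof of Proposition 1 suggests that the exponent in Theorem 1 cannot be lowered below $5/8$. We therefore expect that a bound below $15/8+5/8=5/2$ will require a different route.
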